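\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[a4paper, total={6.5in, 8.6in}]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}

\title{A stable Bernstein theorem for one-sided hypersurfaces in $\mathbb{R}^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete stable minimal hypersurface immersed in $\R^4$ with cubic volume growth is a hyperplane, without assuming that it is two-sided. Under the classical volume hypothesis, this extends Ros's theorem on one-sided surfaces to dimension three. The role usually played by a positive Jacobi field is taken over by a coercivity inequality for the Dirac operator.
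\end{abstract}

\maketitle

\noindent\textbf{Use of AI.} The arguments and the text of this article were produced by a language model, taking Lynch's paper~\cite{Lynch} as a starting point.

\section{Introduction}

A minimal hypersurface $\Sigma \to \R^{n+1}$ is stable if
\[
I(\varphi) = \int_\Sigma |\nabla \varphi|^2 - |A|^2|\varphi|^2 \geq 0
\]
for every compactly supported section $\varphi$ of its normal bundle. When that bundle is trivial, stability is equivalent to the existence of a positive Jacobi field. Lynch~\cite{Lynch} recently proved a Cheng--Yau estimate for such fields when $n \leq 3$. It contains the bound of Schoen~\cite{Schoen} and Chodosh--Li~\cite{ChodoshLi},
\begin{equation}\label{two-sided}
|A(p)| \leq C\dist(p,\partial\Sigma)^{-1},
\end{equation}
for complete two-sided stable minimal hypersurfaces with boundary.

For a one-sided immersion the situation is quite different. Every section of the normal bundle vanishes somewhere, so there is no positive Jacobi field. Cutoff functions and powers of $|A|$ are not admissible variations, and stability does not pass to the two-sided cover. Ros~\cite{Ros} nevertheless proved that there is no complete one-sided stable minimal surface in $\R^3$. Our main result is an analogue in $\R^4$.

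\begin{theorem}\label{main}
Let $\Sigma^3 \to \R^4$ be a complete, connected, stable minimal immersion without boundary, either one-sided or two-sided. Suppose the intrinsic balls about some point satisfy $\vol B(p,r) \leq Cr^3$ for all $r$. Then $\Sigma$ is a hyperplane.
\end{theorem}

Blowing up gives a curvature estimate.

\begin{corollary}\label{estimate}
Let $\Sigma^3 \to \R^4$ be a stable minimal immersion, either one-sided or two-sided. If the intrinsic ball $B(p,R)$ is compactly contained in $\Sigma\setminus\partial\Sigma$ and has volume at most $vR^3$, then
\[
|A(p)| \leq C(v)R^{-1}.
\]
\end{corollary}

Branch points cannot be allowed. The Gauss map of Henneberg's branched minimal surface extends to a diffeomorphism of $\R P^2$, so this surface is stable, and its product with a line has cubic volume growth. The proof of Theorem~\ref{main} must therefore be able to detect a singular set of zero capacity.

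\subsection{Bernstein theorems} Complete two-sided stable minimal surfaces in $\R^3$ are planes, by do Carmo--Peng~\cite{doCarmoPeng}, Fischer-Colbrie--Schoen~\cite{FCS} and Pogorelov~\cite{Pogorelov}. For $3 \leq n \leq 6$, two-sided rigidity was first proved under Euclidean volume growth~\cite{SSY, SchoenSimon, Bellettini}. That hypothesis was removed by Chodosh--Li~\cite{ChodoshLi} for $n=3$, by Chodosh--Li--Minter--Stryker~\cite{CLMS} for $n=4$, by Mazet~\cite{Mazet} for $n=5$, and by Hong--Li--Wang~\cite{HLW} for $n=6$.

One-sided surfaces were treated by Ross~\cite{Ross} in the case of finite total curvature, and by Ros~\cite{Ros} in general. Ros's variations come from $L^2$ harmonic forms, whose existence is a two-dimensional phenomenon. We know of no earlier one-sided Bernstein theorem for $n \geq 3$, even with a volume bound. We have not been able to remove that bound from Theorem~\ref{main}.

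\subsection{The proof} We use two families of variations which are odd in the unit normal $\nu$, and hence make sense on a one-sided hypersurface. For a one-form $\omega$, and a function $\psi$ with values in the spinor module of $\R^4$, we have
\[
I(\nu\wedge\omega) = \int |d\omega|^2+|d^*\omega|^2,
\qquad
I(\nu\cdot\psi) = \int 2|D\psi|^2-|\nabla\psi|^2.
\]
The first family goes back to Savo~\cite{Savo} and Ambrozio--Carlotto--Sharp~\cite{ACS}. It was used in Euclidean space by Li~\cite{Li}, whose rigidity argument we borrow; see also Chodosh--Gianocca~\cite{ChodoshGianocca}. It shows that a counterexample has $\dim H^1_c \leq 2$. The second identity involves the Dirac operator of the immersion, as in B\"ar~\cite{Bar}, and is reminiscent of Micallef's work~\cite{Micallef}. We have not seen it stated before.

Our aim is to produce three compactly supported cohomology classes. We take a counterexample of least density and study its rescalings. Stability makes $D$ coercive and completeness makes it self-adjoint. Both properties survive in the limit, where they force a decomposition into separate hyperplanes. This is the step which excludes branching. Cauchy's formula, applied on each sheet, then shows that the regions where the sheets meet are too sparse to intersect most large spheres. The spheres which miss them carry the required classes.

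\subsection{Outline} The two identities are proved in Section~\ref{sec identities}. Section~\ref{sec density} introduces the least density counterexample, and Section~\ref{sec split} decomposes its limits. The proof is completed in Section~\ref{sec Cauchy}. Appendices~\ref{app limits} and~\ref{app growth} contain two facts about minimal hypersurfaces which do not involve stability.

\subsection{Further questions} Two problems remain.

\begin{question}[Volume growth]
Does Theorem~\ref{main} hold with no volume hypothesis?
\end{question}

\begin{question}[Higher dimensions]
Is there a complete one-sided stable minimal hypersurface in $\R^{n+1}$ for some $4 \leq n \leq 6$?
\end{question}

\section{The Hodge and Dirac calculations}\label{sec identities}

Let $\Sigma\to\R^4$ be a complete stable minimal immersion. Our convention is $d\nu=-A$, so that $\Ric=-A^2$, and we write $J=\Delta+|A|^2$. An expression which is odd in $\nu$ and takes values in a fixed Euclidean space is a tuple of normal sections. We evaluate $I$ on it by summing over components. We will use the Michael--Simon inequality $\|f\|_6\leq C\|\nabla f\|_2$~\cite{MichaelSimon}.

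We identify one-forms with vector fields, and call a one-form harmonic if it is closed and coclosed. In an orthonormal frame $e_i$,
\[
\partial_i(\nu\wedge\omega)=\nu\wedge\nabla_i\omega-Ae_i\wedge\omega.
\]
The squared norms sum to $|\nabla\omega|^2+|A|^2|\omega|^2-|A\omega|^2$. For compactly supported $\omega$, the Bochner formula therefore gives
\begin{equation}\label{Hodge}
I(\nu\wedge\omega)=\int|d\omega|^2+|d^*\omega|^2.
\end{equation}
If $\omega$ is harmonic, differentiating once more gives
\[
J(\nu\wedge\omega)=-2\sum_i Ae_i\wedge\nabla_i\omega.
\]
This vanishes exactly where the symmetric tensors $A$ and $\nabla\omega$ commute. Let $\eta$ be a cutoff, let $\omega$ be harmonic on its support, and let $\varphi$ be supported in the interior of $\{\eta=1\}$. Then \eqref{Hodge} and the Cauchy--Schwarz inequality for $I$ yield
\begin{equation}\label{CS}
\bigg(\int\langle J(\nu\wedge\omega),\varphi\rangle\bigg)^2\leq I(\varphi)\int|\nabla\eta|^2|\omega|^2.
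\end{equation}

\begin{lemma}\label{forms}
Suppose $\Sigma$ is connected and one-sided, and let $\mathcal H$ be its space of $L^2$ harmonic one-forms. Then $[A,\nabla\omega]=0$ for all $\omega\in\mathcal H$, and
\[
\dim H^1_c(\Sigma;\R)\leq\dim\mathcal H\leq2.
\]
If no nonzero linear function has its differential in $L^2$, then $\dim\mathcal H\leq1$.
\end{lemma}
\begin{proof}
The commutation follows from \eqref{CS}. The first inequality is Carron's~\cite{Carron}. Indeed, if a compactly supported closed form is orthogonal to $\mathcal H$, the Sobolev inequality gives it a primitive in $L^6$. This primitive is locally constant outside a compact set, so it has compact support.

There is an open set where the three principal curvatures are distinct. Otherwise an open piece of $\Sigma$ would lie in a catenoid~\cite{doCarmoDajczer}. By analyticity all of $\Sigma$ would lie in it, and $\Sigma$ would be two-sided.

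On this open set, a harmonic form with $[A,\nabla\omega]=0$ has $\nabla\omega=\operatorname{diag}(b_1,b_2,b_3)$ in the principal frame. The Ricci identity expresses $e_k(b_i)$, for $k\neq i$, linearly in terms of $\omega$ and $b$. The relation $\sum b_i=0$ does the same for $e_i(b_i)$. Such forms are thus determined by $(\omega,b)$ at one point, and make up a space of dimension at most five.

This space contains the four-dimensional space of differentials of linear functions. At most one dimension of the latter lies in $L^2$, since $|dx_1|^2+|dx_2|^2\geq1$ in any orthonormal coordinates. The remaining claims follow.
\end{proof}

Let $\mathbb S$ be the complex spinor module of $\R^4$, on which vectors act skew-adjointly with $v\cdot v=-|v|^2$. For $\psi:\Sigma\to\mathbb S$ we set
\[
D\psi=\sum_{i=1}^3e_i\cdot\partial_i\psi=\sum_{a=1}^4E_a\cdot\delta_a\psi.
\]
Here $E_a$ is the standard basis of $\R^4$, and $\delta_a$ is differentiation along its tangential part. By minimality each $\delta_a$ is skew-symmetric, so $D$ is symmetric. By completeness $D$ is essentially self-adjoint~\cite{Chernoff}. The symbol $\nabla\psi$ always denotes the componentwise gradient.

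\begin{proposition}\label{Dirac}
For compactly supported $\psi$ we have
\begin{equation}\label{coercive}
\int|\nabla\psi|^2\leq2\int|D\psi|^2.
\end{equation}
Consequently $D$ is self-adjoint on $H^1$, and every $\phi\in L^2(\Sigma;\mathbb S)$ satisfies
\begin{equation}\label{dual}
\|\phi\|_2\leq\sqrt2\sup_{\psi\in C_c^\infty}\frac{|\int\langle\phi,D\psi\rangle|}{\|\nabla\psi\|_2}.
\end{equation}
\end{proposition}
\begin{proof}
Set $X=\operatorname{Re}\int\sum_i\langle\nu\cdot\partial_i\psi,Ae_i\cdot\psi\rangle$. From $\partial_i(\nu\cdot\psi)=\nu\cdot\partial_i\psi-Ae_i\cdot\psi$ we get $I(\nu\cdot\psi)=\int|\nabla\psi|^2-2X$. From
\[
D^2\psi=-\Delta\psi+\sum_iAe_i\cdot\nu\cdot\partial_i\psi
\]
we get $\int|D\psi|^2=\int|\nabla\psi|^2-X$. Eliminating $X$ and using stability proves \eqref{coercive}. In particular $D$ has no $L^2$ kernel, so $D(C_c^\infty)$ is dense in $L^2$. This gives \eqref{dual}.
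\end{proof}

\section{A counterexample of least density}\label{sec density}

From now on we suppose that Theorem~\ref{main} is false. We write $B_r(x)$ for balls in $\R^4$, and $\Sigma\cap B_r(x)$ for their preimages. By Appendix~\ref{app growth}, a counterexample is proper and has finite density at infinity, $\lim_{r\to\infty}\vol(\Sigma\cap B_r)/(\frac43\pi r^3)$.

Let $\Theta$ be the infimum of this density over all complete, connected, nonflat, stable minimal immersions. The usual point-picking argument, applied to a minimising sequence, shows that $\Theta$ is attained. We call the immersions which attain it \emph{extremal}.

By \eqref{two-sided} an extremal immersion is one-sided. It is therefore not embedded. The monotonicity formula at a double point, together with its equality case, gives
\[
\Theta>2.
\]

For extremal $\Sigma$ we define a positive $1$-Lipschitz function on $\R^4$ by
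\[
\rho(x)=\min_{y\in\Sigma}\big(|x-y|+|A(y)|^{-1}\big).
\]
A point $z\in\Sigma$ is a \emph{core} if $\rho(z)|A(z)|=1$. Any point $z(x)$ which realises the minimum for $x$ is a core.

All limits below are taken along a fixed free ultrafilter. Given extremal immersions $\Sigma_j$, let $V$ be their varifold limit and set
\[
Z=\{x\in\R^4:\rho_j(x)\to0\}.
\]
Away from $Z$ the $\Sigma_j$ converge smoothly to a proper stable minimal immersion $N\to\R^4\setminus Z$.

\begin{lemma}\label{cases}
Suppose $0\in Z$, and let $E$ be the span of $Z$. Then $V$ is a cone of density $\Theta$ about each point of $Z$, and one of the following holds.
\begin{enumerate}
\item $\dim E=3$ and $V=\Theta E$.
\item $\dim E=2$ and each component of $N\setminus E$ is a half-hyperplane bounded by $E$.
\item $\dim E=1$ and each component of $N\setminus E$ is a finite cover of $P\setminus E$, for some hyperplane $P\supset E$.
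\item $Z=\{0\}$ and $N$ is the cone over a closed minimal surface $\Gamma$ immersed in $S^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Point-picking near $z\in Z$ produces a complete nonflat stable limit, whose density is at least $\Theta$. By monotonicity the density of $V$ at $z$ is at least $\Theta$. Since all its density ratios are at most $\Theta$, it is a cone about $z$. If $z,z'\in Z$ are distinct, then on $N$ both $x-z$ and $x-z'$ are tangent and lie in the kernel of $A$. As $A$ is traceless, $N$ is flat. The list follows.
\end{proof}

\begin{proposition}\label{no cones}
In case (4) of Lemma~\ref{cases}, $\Gamma$ is a union of great spheres.
\end{proposition}
\begin{proof}
Suppose not. We first find a single extremal immersion all of whose tangent cones at infinity are nonflat.

Let $\mathcal C$ be the set of nonflat stable cones of density $\Theta$ over closed immersed surfaces. Their links have uniformly bounded curvature. Otherwise a blow-up would be the product of a line with a complete nonflat stable surface in $\R^3$, contrary to Ros's theorem~\cite{Ros}. By Almgren's theorem~\cite{Almgren}, a component of a link is either a great sphere or has $\chi\leq0$. Hence $\mathcal C$ is compact. It is disjoint from the closed set $\mathcal F$ of varifolds whose tangent planes take at most $2\Theta$ values.

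By Lemma~\ref{cases}, if $z$ is a core and $r/\rho(z)$ is large, then $(\Sigma-z)/r$ is close to $\mathcal C\cup\mathcal F$. By continuity it stays close to the same one of these two sets as $r$ varies. Apply this at a point where $|A|$ is largest on $\Sigma_j\cap B_1$, and blow up there. We obtain an extremal $\Sigma$ with bounded curvature, all of whose blow-downs converge smoothly away from $0$ to elements of $\mathcal C$. Outside a compact set, $\Sigma$ is diffeomorphic to $\Gamma\times[1,\infty)$, where $\Gamma$ now denotes the link of one of these cones.

\emph{The restriction $H^1(\Sigma;\R)\to H^1(\Gamma;\R)$ is zero.} Suppose some class has nonzero restriction. Let $e(R)$ be the squared $L^2$ norm of its harmonic representative on the surface $\{|x|=R\}$. Because the annuli become conical, $e(tR)/e(R)\to1$ locally uniformly in $t>0$. Patching these representatives over dyadic annuli, we get a closed form in the class whose energy on $\Sigma\cap B_R$ is at most $CRe(R)$.

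Let $\omega_R$ be the representative of least energy on $\Sigma\cap B_R$, divided by $e(R)^{1/2}$. After rescaling to the unit ball, these forms subconverge to a harmonic form $\omega$ of finite energy on the unit ball of a cone in $\mathcal C$. We have $\omega=\alpha+dh$, where $\alpha\neq0$ is pulled back from a harmonic form on the link, and $h$ is harmonic with finite energy. Separating variables, $dh=o(|x|^{-1})$ as $x\to0$, with corresponding estimates for its derivatives.

The inequality \eqref{CS} passes to the limit. It gives
\[
\bigg(\int\langle J(\nu\wedge\omega),\varphi\rangle\bigg)^2\leq CI(\varphi)
\]
for $\varphi$ supported in $B_{1/2}\setminus\{0\}$. Replace $\varphi$ by $\varphi(\cdot/\varepsilon)$ and let $\varepsilon\to0$. The right-hand side is $O(\varepsilon)$, and $J(\nu\wedge\alpha)$ is homogeneous of degree $-3$. Hence $[A,\nabla\alpha]=0$. But $[A,\nabla\alpha]\partial_r=-A\alpha/r$. Since $\alpha$ vanishes on great spheres, and $A$ is invertible almost everywhere on the other components of the link, this is a contradiction.

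\emph{Conclusion.} Let $k$ be the number of components of $\Gamma$, and let $b_i$ be the Betti numbers of $\Sigma$. The previous step gives $\dim H^1_c=b_1+k-1$. Also
\[
1-b_1+b_2=\tfrac12\chi(\Gamma)\leq k-1,
\]
so $\dim H_c^1\geq1+b_2$. No nonzero linear function has its differential in $L^2$, since the cones are nonflat. Lemma~\ref{forms} now shows that $b_2=0$, and that there is a nonzero $\omega\in\mathcal H$.

By the Codazzi equation and $[A,\nabla\omega]=0$, the form $A\omega$ is closed. It takes values in the normal bundle, and lies in $L^2$. Its class on each end vanishes, since a nonzero class would require energy at least $R^{1-o(1)}$ on $B_{2R}\setminus B_R$. By the Poincar\'e inequality on dyadic annuli, it has a primitive $g$ on each end with $g/|x|\in L^2$. The first compactly supported cohomology with coefficients in the normal bundle is $H_2(\Sigma;\R)=0$, so $g$ extends to a global primitive.

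Our decay estimates justify integrating by parts, and using $g$ in the stability inequality. The Bochner formula gives $\|\nabla\omega\|_2=\|A\omega\|_2=\|\nabla g\|_2$. Since $\Delta g=\langle A,\nabla\omega\rangle$, we find
\[
\int|\nabla\omega+gA|^2=\|\nabla g\|_2^2-2\|\nabla g\|_2^2+\|gA\|_2^2=-I(g)\leq0.
\]
Thus $\nabla\omega=-gA$, and $\omega-g\nu$ is a constant vector. This makes $\omega$ the differential of a linear function, which is impossible.
\end{proof}

It follows that $N$ is flat whenever $Z\neq\emptyset$, and that then $\rho_j\to\dist(\cdot,Z)$. On the other hand, suppose $0$ is a core of $\Sigma_j$ and $\rho_j(0)=1$. Then $N$ is nonflat, so $Z=\emptyset$. A nonflat component of $N$ already has density $\Theta$, so $N$ is connected. This compactness has the following consequences.

\begin{lemma}\label{cores}
For each $L$ there is a constant $C$ such that, for all cores $z,z'$ of an extremal $\Sigma$:
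\begin{enumerate}
\item If $|z-z'|\leq L\rho(z)$, then $\rho(z')\geq\rho(z)/C$.
\item $\inf_c\int_{\Sigma\cap B_{L\rho(z)}(z)}|f-c|^2\leq C\rho(z)^2\int_{\Sigma\cap B_{C\rho(z)}(z)}|\nabla f|^2$ for all $f$.
\end{enumerate}
Moreover, as $r/\rho(z)\to\infty$, one component of $\Sigma\cap B_r(z)$ contains all but $o(r^3)$ of its volume.
\end{lemma}

For the last assertion, apply monotonicity to the component containing $\Sigma\cap B_{L\rho(z)}(z)$, where $L$ is large.

\begin{lemma}\label{unbounded}
The set $Z$ is either empty or unbounded.
\end{lemma}
\begin{proof}
Otherwise, shrinking the $\Sigma_j$ by slowly growing factors gives a sequence with $Z=\{0\}$. Then $N$ consists of $\Theta\geq3$ punctured hyperplanes. By Lemma~\ref{cores}, all $\Theta$ spheres in $\Sigma_j\cap\partial B_1$ lie in the boundary of one component $W$ of $\Sigma_j\cap\overline{B_1}$. By \eqref{two-sided}, $W$ is nonorientable.

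Capping off its boundary gives a closed nonorientable three-manifold. This has $\chi=0$ and $b_3=0$, and hence $b_1\geq1$. So there is a closed form, supported in the interior of $W$, which is not exact on $W$.

Let $\zeta(|x|)$ increase from $0$ to $1$ in a collar of $\partial W$, and restrict $d\zeta$ to each of the first $\Theta-1$ components of the collar. Every component of $\Sigma_j\setminus W$ is unbounded, by the maximum principle. It follows that our $\Theta$ forms are independent in $H^1_c$. This contradicts Lemma~\ref{forms}.
\end{proof}

\section{Decomposition of limits into sheets}\label{sec split}

Fix a sequence of extremal immersions with $0\in Z$. The set $Z$ could be a whole hyperplane, so we describe the limit by means of its functions.

Consider the Hilbert space of bounded sequences $f_j\in L^2(\Sigma_j)$, with inner product $\lim\int f_jg_j$, modulo null sequences. Let $\V_0$ consist of the classes of sequences which are bounded in $H^1\cap L^\infty$ and supported in a fixed ball. Let $\LL$ be the closure of $\V_0$, and let $\Pi$ be the orthogonal projection onto $\LL$.

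Let $\V$ consist of the elements of $\LL$ with a representative bounded in $H^1$. By the Sobolev inequality, a sequence bounded in $H^1$ defines an element of $\V$ precisely when no $L^2$ mass escapes to infinity. We define $\V_{\rm loc}$ using cutoffs on $\R^4$. For $f\in\V$ we set
\[
\partial_af=\Pi(\delta_af_j).
\]
Since $\delta_a$ is skew-symmetric, $\partial_a$ is well defined and skew-symmetric. By truncation, each $f\in\V$ is a limit of elements $f^k\in\V_0$ with $\partial_af^k\rightharpoonup\partial_af$.

Multiplication by a uniformly bounded sequence which is locally in $\LL$ preserves $\LL$, and so commutes with $\Pi$. The product and chain rules therefore hold for bounded elements of $\V_{\rm loc}$. The entries $T_{ab}=\delta_ax_b$ of the tangent projection are such multipliers. Indeed, they converge in measure to constants in case (1) of Lemma~\ref{cases}, and smoothly away from $E$ in the other cases. The matrix $T$ takes finitely many values, and $\partial_a=\sum_bT_{ab}\partial_b$.

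\begin{lemma}\label{null}
For $f,g\in\V$ we have $\langle\partial_af,\partial_bg\rangle=\langle\partial_bf,\partial_ag\rangle$.
\end{lemma}
\begin{proof}
Approximating one argument at a time, we may assume $f,g\in\V_0$.

Suppose $\dim E=3$. We apply Lemma~\ref{multivalued}, with $\chi_j=1$, to $(f,g,h)$ for arbitrary $h\in\V_0$. This shows that $\partial_af$ and $\partial_ag$ are represented by the derivatives of the $\Theta$-valued limit of $(f,g)$. The claim is then the last statement of that lemma.

If $\dim E\leq2$, then $\LL=L^2(N)$, $\V\subset H^1(N)$, and $\partial$ is the usual gradient. If $\dim E\leq1$, then $E$ has zero capacity, and we can integrate by parts on each flat component of $N\setminus E$.

Suppose $\dim E=2$. Write the half-hyperplanes as $\{y+t\tau_i:y\in E,\ t>0\}$, for $1\leq i\leq k$. Let $F_i(t,y)=(f_i,g_i)$ be the restriction of $(f,g)$ to the $i$-th one. The Jacobians in the $y$ variables integrate to zero, so we must show that
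\begin{equation}\label{wings}
\int\sum_i\tau_i\otimes(\partial_tf_i\nabla_yg_i-\partial_tg_i\nabla_yf_i)\,dt\,dy=0.
\end{equation}
For a cutoff $\eta$ on $\R^4$ and any smooth $\Phi$, the gradient of $\eta\Phi(f,g)$ has integral zero on $\Sigma_j$, and hence on $N$. Thus $\sum_i\Phi(F_i)\tau_i=0$ almost everywhere on $E$.

This means that the trace of $(F_1,\dots,F_k)$ takes values in a finite union $K$ of linear subspaces. Each subspace consists of the tuples which are constant on the classes of a partition of $\{1,\dots,k\}$, with $\sum\tau_i=0$ over each class. Being a polyhedral cone, $K$ is a Lipschitz retract of $\R^{2k}$. The integral in \eqref{wings} depends only on the trace, so we may compose with the retraction. For a map with values in $K$, the integrand vanishes almost everywhere.
\end{proof}

An idempotent in $\V_{\rm loc}$ has, on each ball, representatives $\chi_j$ as in Lemma~\ref{multivalued}. To obtain them, compose with a function which is $0$ below $\frac13$ and $1$ above $\frac23$. Then $\nabla\chi_j\to0$ in $L^1$, so idempotents are annihilated by $\partial$.

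\begin{lemma}\label{structure}
There are idempotents $\chi_1,\dots,\chi_q\in\V_{\rm loc}$ with sum $1$, hyperplanes $P_i\supset Z$, and positive integers $\theta_i$ with sum $\Theta$, such that $\chi_i\Sigma_j\to\theta_iP_i$ and
\[
\V=\bigoplus_i\chi_iH^1(P_i).
\]
Every $f\in\V$ has a representative with $\lim\int|\nabla f_j|^2\leq2(\|f\|^2+\|\partial f\|^2)$.
\end{lemma}
\begin{proof}
Consider the symmetric operator $D=\sum E_a\cdot\partial_a$ on $\V\otimes\mathbb S$. Given $\phi\in\LL\otimes\mathbb S$, solve $(D\pm i)\psi_j=\phi_j$ on $\Sigma_j$. By Proposition~\ref{Dirac},
\[
\|\psi_j\|^2+\tfrac12\|\nabla\psi_j\|^2\leq\|\phi_j\|^2.
\]
For bounded Lipschitz $\eta$ we have $\|\eta\psi_j\|\leq\|\eta\phi_j\|+\sup|\nabla\eta|\,\|\phi_j\|$, so no mass escapes to infinity. Thus $\psi\in\V\otimes\mathbb S$ and $(D\pm i)\psi=\phi$. It follows that $D$ is self-adjoint.

By Lemma~\ref{null}, $\|D\psi\|=\|\partial\psi\|$. Together with the displayed estimate, this proves the last assertion. It also shows that the form $\|\partial f\|^2$ is closed on $\V$, that $\V_0$ is a core for it, and that the associated operator $-\Delta$ equals $D^2$. In particular
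\begin{equation}\label{regularity}
f\in\operatorname{dom}\Delta\quad\Longrightarrow\quad\partial_af\in\V,
\end{equation}
and for such $f$ Lemma~\ref{null} gives $\partial_a\partial_bf=\partial_b\partial_af$.

Smooth compactly supported functions on $\R^4$ lie in $\operatorname{dom}\Delta$, by minimality. So \eqref{regularity} gives $T_{ab}\in\V_{\rm loc}$. The idempotents corresponding to the finitely many values of $T$ are polynomials in $T$, and they split $\V$ as a direct sum. We may therefore work in one summand, where $T$ is the projection onto a fixed hyperplane $P$. The corresponding part of $V$ is supported in $P$, and $P\supset Z$, because $V$ is a cone about each point of $Z$.

For $u,g\in\operatorname{dom}\Delta$, commuting derivatives gives $\langle\partial_au,\Delta g\rangle=-\langle\Delta u,\partial_ag\rangle$. So $\partial_a$ commutes with the resolvent of $\Delta$, and the bounded skew-adjoint operators $\partial_a(1-\Delta)^{-1/2}$ commute with each other. Hence the $\partial_a$ generate a unitary representation $U$ of $P$ which preserves $\V$. The product rule gives
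\[
U(v)\eta(x)U(-v)=\eta(x+v).
\]
By the Stone--von Neumann theorem~\cite{Mackey}, our summand of $\LL$ is $L^2(P;\mathfrak h)$ for some Hilbert space $\mathfrak h$, with $x$ and $\partial$ acting in the standard way. The corresponding summand of $\V$ is $H^1(P;\mathfrak h)$.

Here $\mathfrak h$ is the space of $f\in\V_{\rm loc}$ with $\partial f=0$. By the chain rule and closedness of the form, it contains the indicators of the superlevel sets of its elements. So it is the closed span of its idempotents. For a nonzero idempotent $\chi$, the limit of $\chi\Sigma_j$ is invariant under translations of $P$. It is thus $\theta P$, and $\theta$ is a positive integer by Lemma~\ref{multivalued}. There are therefore finitely many minimal idempotents, and these are the $\chi_i$.
\end{proof}

In particular $\Theta$ is an integer. To show that each $\theta_i$ is one, we need a version of this decomposition at a finite scale. A \emph{splitting} of $B_r(x)$ is a tuple of $H^1$ functions $f_1,\dots,f_\Theta:\Sigma\cap B_r(x)\to[0,1]$ such that
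\[
f_if_k=0\quad\text{for }i\neq k,\qquad\int|\nabla f_i|^2\leq\Lambda r.
\]
Its \emph{defect} is $1-\min_i\int f_i/(\frac43\pi r^3)$. We can fix $\Lambda$, and then $\varepsilon_0>0$, depending only on $\Theta$, so that the following hold for any ball whose centre lies in every $P_i$.
\begin{enumerate}
\item[(S1)] If all $\theta_i=1$, the ball has splittings with defect tending to zero.
\item[(S2)] If the ball has splittings with defect at most $\varepsilon_0$, then all $\theta_i=1$. If the defects tend to zero, the splittings represent the $\chi_i$ in some order.
\end{enumerate}
For (S1), scale the ball to have radius one, and apply the last assertion of Lemma~\ref{structure} to a cutoff times $\chi_i$. This gives representatives $h_i$ with bounded energy. Take $\min\{1,(3g_i-1)_+\}$, where $g_i=h_i-\sum_{k\neq i}|h_k|$.

For (S2), write the limits as $f_i=\sum_k\chi_kf_{ik}$. For fixed $k$ the $f_{ik}$ are bounded in $H^1$, their pairwise products vanish, and their sum is within $C\varepsilon_0$ of $1$ in $L^1$. By Rellich's theorem, if $\varepsilon_0$ is small then each is close to the constant $0$ or $1$. It equals that constant if the limiting defect is zero. Each $i$ therefore requires its own $k$, so $q=\Theta$.

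\begin{proposition}\label{multiplicity one}
In Lemma~\ref{structure} we have $\theta_i=1$ for all $i$.
\end{proposition}
\begin{proof}
Suppose first that $Z$ is not a hyperplane. Then each $P_i$ contains a point outside $Z$ and outside the hyperplanes distinct from $P_i$. Near it, $\Sigma_j$ consists of $\sum_{P_k=P_i}\theta_k$ separate graphs. Their indicators are locally in $\V$, so there must be that many indices $k$ with $P_k=P_i$.

Now suppose $Z$ is a hyperplane $P$. The tilt excess of $\Sigma_j$ relative to $P$ tends to zero. By the Vitali covering lemma, there are points $x_j\in\Sigma_j\cap B_1$ such that
\[
\sup_{r\leq1}r^{-3}\int_{\Sigma_j\cap B_r(x_j)}|T-P|^2\to0.
\]
Rescale about $x_j$ by any radii $r_j\in[\rho_j(x_j),1]$. The core $z(x_j)$ lies in the closed unit ball, and the tilt excess there still tends to zero. By compactness at cores, the rescaled value of $\rho$ at this core tends to zero: otherwise the limit would be smooth, connected and flat on an open set, but not flat. So Lemma~\ref{structure} applies, and the varifold limit is again $\Theta P$.

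For $r_j=\rho_j(x_j)$ the new set $Z$ misses the open unit ball. The first case and (S1) then provide splittings of $B_{r_j}(x_j)$ with small defect. Let $r_j\leq1$ be the largest number of the form $2^k\rho_j(x_j)$ for which $B_{r_j}(x_j)$ has a splitting with defect at most $\varepsilon_0$. By (S2), the limit at scale $r_j$ has all $\theta_i=1$. By (S1) and maximality, $2r_j>1$. So this limit is the original one, up to a similarity.
\end{proof}

We call $\chi_1,\dots,\chi_\Theta$ the \emph{sheets} of the sequence. Each behaves like a single flat hyperplane, in the following sense.

\begin{corollary}\label{sheet}
Let $B$ be a ball centred in $Z$, and suppose $\int_{\Sigma_j\cap B}|\nabla f_j|^{3/2}\leq C$. For each $i$ there are constants $c_j$ and $f\in W^{1,3/2}(P_i\cap B)$ with these properties. The distribution of $(x,f_j-c_j)$ under $\chi_i\vol$ converges to that of $(x,f)$ on $P_i$, and $\chi_i\nabla f_j\vol$ converges weakly to $\nabla f\vol_{P_i}$.
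\end{corollary}
\begin{proof}
Let $c_j$ be a median of $f_j$ with respect to $\chi_i\vol$. Apply Lemma~\ref{multivalued}, with $\theta=1$, to the truncations of $f_j-c_j$ at $\pm\lambda$. The limits have median zero, so they are bounded in $L^3$ independently of $\lambda$. The truncated set therefore has limiting $\chi_i\vol$ measure $O(\lambda^{-3})$. Now let $\lambda\to\infty$.
\end{proof}

\section{Application of the Cauchy formula}\label{sec Cauchy}

We now fix one extremal $\Sigma$. A sequence of balls $B_{r_j}(z_j)$ is \emph{large} if the $z_j$ are cores and $r_j/\rho(z_j)\to\infty$. Section~\ref{sec split} applies to the rescalings $(\Sigma-z_j)/r_j$. For a function $f$ on $\Sigma$ we set
\[
Gf(x)=\sup_{r>0}\bigg(r^{-3}\int_{\Sigma\cap B_r(x)}|\nabla f|^{3/2}\bigg)^{2/3}.
\]
Balls centred on $\Sigma$ have volume comparable to $r^3$, so the maximal theorem gives $\|Gf\|_2\leq C\|\nabla f\|_2$.

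The sheets at different scales can be labelled consistently.

\begin{proposition}\label{labels}
There are a constant $K_0$ and a measurable partition $\Sigma=L_1\cup\dots\cup L_\Theta$ with the following properties.
\begin{enumerate}
\item The indicators $1_{L_i}$ are locally constant on the set $\Omega$ of points $x$ such that $|x-z|\geq K_0\rho(z)$ for all cores $z$.
\item Along every large sequence, the $1_{L_i}$ represent the sheets in $L^2_{\rm loc}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call $B_r(z)$ admissible if $z$ is a core, $r$ is a power of $2$, and $r\geq K_0\rho(z)$. For each such ball choose a splitting $f^{z,r}$ whose defect is within $\rho(z)/r$ of the infimum. By (S1) and (S2), these represent the sheets along every large sequence. Each time we take $K_0$ large below, the claim follows by contradiction from this fact and Corollary~\ref{sheet}.

Suppose $B_{r'}(z')\subset B_r(z)$ are admissible and $r\leq2^{10}r'$. For $K_0$ large, there is a unique permutation which matches their splittings to within $2^{-40}r'^3$ in $L^1$ on the smaller ball. These matchings compose correctly on nested triples with total ratio at most $2^{10}$.

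Order the splittings so that consecutive concentric balls match. Then a nested pair with ratio at most $2^9$ matches if and only if the pair with doubled radii does. Fix a core $z_0$, and use the remaining freedom to make $B_r(z)$ match $B_{2r}(z_0)$ for large $r$. By repeated doubling, every nested pair with ratio at most $2^8$ now matches.

Given $x\in\Omega$, set $z=z(x)$, and let $r_x$ be the power of $2$ in $[4\rho(x),8\rho(x))$. The intrinsic ball $U_x$ of radius $\rho(x)/4$ about $x$ has bounded geometry at that scale. For $K_0$ large, there is exactly one $k$ for which $f^{z,r_x}_k$ has average close to $1$ on $U_x$. We put $x$ in $L_k$. Comparing with $B_{8r_x}(z)$ shows that $k$ is independent of the choice of $z(x)$, and is locally constant. We put the complement of $\Omega$ in $L_1$. This proves (1).

For (2), take a large sequence of admissible balls, rescaled to $B_1$, and let $f$ be the $i$-th function of its splitting. As the sequence is arbitrary, it suffices to show that $f-1_{L_i}\to0$ in measure on $B_{1/100}$.

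By compactness at cores, each ball $B_{\rho(z)}(z)$ contributes at least $c\rho(z)^3$ to $\int\min_k|T-P_k|^2$. This integral tends to zero on compact sets. By Lemma~\ref{cores}(1) and the Vitali lemma, so does the volume of the complement of $\Omega$.

Fix a small power of two $\delta$. On $\{\rho\geq\delta/8\}$ the convergence is smooth, and the claim follows from the consistency of the labels. Suppose $x\in\Omega\cap L_k$ and $\rho(x)<\delta/8$. Let $m(r)$ be a median of $f$ with respect to $f_k^{z(x),r}\vol$. By consistency, $m(\delta)$ tends to $1$ if $k=i$ and to $0$ otherwise, uniformly in $x$.

For $K_0$ large and $r_x\leq r\leq\delta$, Corollary~\ref{sheet} gives $|m(r)-m(2r)|\leq CrGf(x)$. Here $\nabla f$ is extended by zero outside $B_1$. In the same way, $m(r_x)$ is within $Cr_xGf(x)$ of the median of $f$ over $U_x$, and so is $f(x)$ for almost every $x$. Summing, we obtain
\[
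|f(x)-m(\delta)|\leq C\delta\,Gf(x).
\]
Since $Gf$ is bounded in $L^2$ and $\delta$ is arbitrary, (2) follows.
\end{proof}

Let $\mathcal N$ be a maximal set of cores for which the balls $B_{\rho(z)}(z)$ are disjoint. By Lemma~\ref{cores}(1), any fixed dilates of these balls have bounded overlap. The next estimate says that the cores are sparser than a curve. For $m$ cores of unit size, spaced evenly along a line, its left-hand side would have order $m\log m$.

\begin{proposition}\label{sparse}
There is a constant $C$ such that, for every finite $F\subset\mathcal N$,
\[
\sum_{z,z'\in F}\frac{\rho(z)\rho(z')}{|z-z'|+\rho(z)+\rho(z')}\leq C\sum_{z\in F}\rho(z).
\]
\end{proposition}
\begin{proof}
Let $\beta$ be a smooth radial probability density supported in the unit ball of $\R^3$. Let $b(t)$ be its mass in the ball of radius $t$. On $\R^4$ we define
\[
\beta_{z,r}(x)=r^{-3}\beta\Big(\frac{|x-z|}{r}\Big),\qquad
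k_{z,r}(x)=b\Big(\frac{|x-z|}{r}\Big)\frac{x-z}{4\pi|x-z|^3}.
\]
On a hyperplane $P$ through $z$, the field $k_{z,r}$ is a gradient with divergence $\beta_{z,r}$. Hence we have Cauchy's formula,
\begin{equation}\label{flat Cauchy}
\int_P(\beta_{z,r}-\beta_{z,2r})\psi=\int_P(k_{z,r}-k_{z,2r})\cdot D\psi.
\end{equation}

To transfer this to $\Sigma$, we need averages which ignore a small set of mislabelled points. Given $\delta>0$, the trimmed mean of a real function on a probability space is the average of its quantile function over $[\delta,1-\delta]$. It commutes with adding constants, and is continuous under convergence in distribution. It differs from the mean by at most $C\delta^{2/3}\inf_c\|f-c\|_3$. Let $m_i(z,r)$ be the componentwise trimmed mean of $\psi$ with respect to the normalisation of $1_{L_i}\beta_{z,r}\vol$.

Given $\varepsilon>0$, we claim there are $\delta$ and $K$ such that, for all cores $z$, all $r\geq K\rho(z)$ and all $\psi$,
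\begin{equation}\label{one scale}
\bigg|m_i(z,r)-m_i(z,2r)-\int_{L_i}(k_{z,r}-k_{z,2r})\cdot D\psi\bigg|
\leq\varepsilon r\bigg(r^{-3}\int_{\Sigma\cap B_{4r}(z)}|\nabla\psi|^{3/2}\bigg)^{2/3}.
\end{equation}
Suppose this fails along a large sequence. Rescale so that $r=1$, and normalise $\psi$ so that the left-hand side equals $\varepsilon$. The integral on the right is then at most $1$. By Corollary~\ref{sheet}, Proposition~\ref{labels} and \eqref{flat Cauchy}, the limit of the left-hand side is at most $C\delta^{2/3}$. For small $\delta$ this is a contradiction.

Set $r_z=K\rho(z)$, $k_z=k_{z,r_z}$, $g_z=(r_z+|x-z|)^{-2}$ and $d(z,z')=|z-z'|+r_z+r_{z'}$. The right-hand side of \eqref{one scale} is at most $C\varepsilon r^{-2}\int_{\Sigma\cap B_r(z)}G\psi$. For compactly supported $\psi$, summing over $r=r_z,2r_z,\dots$ therefore gives
\begin{equation}\label{Cauchy}
\bigg|m_i(z,r_z)-\int_{L_i}k_z\cdot D\psi\bigg|\leq C\varepsilon\int g_z\,G\psi.
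\end{equation}
After increasing $K$, we also have
\begin{equation}\label{kernels}
\int_\Sigma g_zg_{z'}\leq\frac{C}{d(z,z')},\qquad
\int_{L_i}\langle k_z,k_{z'}\rangle\geq\frac{1}{8\pi d(z,z')}.
\end{equation}
The first bound follows from the volume growth. For the second, rescale so that $d(z,z')=1$ and let $K\to\infty$. Both centres converge to points of $Z$, and the integrands are uniformly integrable. The integral thus converges to one over $P_i$. That integral is the Newtonian interaction of two probability measures whose supports have all mutual distances at most $1$, so it is at least $1/4\pi$.

The constants $C$ in \eqref{Cauchy} and \eqref{kernels} are independent of $\varepsilon$ and $K$. Define
\[
S=\sum_{z\in F}\rho(z),\qquad
W=\sum_{z,z'\in F}\frac{\rho(z)\rho(z')}{d(z,z')},\qquad
Y=(1_{L_1}-1_{L_2})\sum_{z\in F}\rho(z)k_z.
\]
By \eqref{kernels}, $\|Y\|_2^2\geq W/4\pi$ and $\|\sum\rho(z)g_z\|_2^2\leq CW$. All the sheets are joined near each core, so Lemma~\ref{cores}(2) gives
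\[
|m_1(z,r_z)-m_2(z,r_z)|^2\leq C_\varepsilon\,\rho(z)^{-1}\int_{\Sigma\cap B_{C_\varepsilon\rho(z)}(z)}|\nabla\psi|^2.
\]
Combining this with \eqref{Cauchy} and bounded overlap, we obtain
\[
\bigg|\int Y\cdot D\psi\bigg|\leq\big(C_\varepsilon S^{1/2}+C\varepsilon W^{1/2}\big)\|\nabla\psi\|_2.
\]
Now apply \eqref{dual} with $\phi=Y\cdot s$, for a constant unit spinor $s$. The result is $W^{1/2}\leq C_\varepsilon S^{1/2}+C\varepsilon W^{1/2}$. Fixing $\varepsilon$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{cores}(1) there is $K_1$ such that the balls $B_{K_1\rho(z')}(z')$, $z'\in\mathcal N$, cover $B_{2K_0\rho(z)}(z)$ for every core $z$. Call a sphere \emph{good} if it misses the closures of these balls. The labels are locally constant near a good sphere. We first find many good spheres.

Fix $z_0\in\mathcal N$, and let $\sigma(R)$ be the sum of $\rho$ over $\mathcal N\cap B_R(z_0)$. Lemma~\ref{cores}(1) implies that $\rho(z)=o(|z-z_0|)$ as the core $z$ tends to infinity. So Proposition~\ref{sparse} gives $\sigma(R)\leq CR$ for large $R$, and there are $R_j\to\infty$ with $\sigma(4R_j)\leq5\sigma(R_j)$. Applying the proposition again, we find $z_j\in\mathcal N\cap B_{R_j}(z_0)$ such that
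\[
\sum_{z'\in\mathcal N\cap B_{4R_j}(z_0),\ z'\neq z_j}\frac{\rho(z')}{|z_j-z'|}\leq C.
\]

Consider the spheres $\partial B_t(z_j)$ with $t\leq R_j$. Cores outside $B_{4R_j}(z_0)$ spoil none of them. Cores with $|z_j-z'|\leq2K_1\rho(z')$ only spoil radii $t\leq C\rho(z_j)$, by Lemma~\ref{cores}(1). Any other core spoils an interval whose $dt/t$ measure is at most $C\rho(z')/|z_j-z'|$.

The bad radii in $[C\rho(z_j),R_j]$ thus have bounded logarithmic measure, while $R_j/\rho(z_j)\to\infty$. We can therefore choose a large sequence $B_{t_j}(z_j)$ such that, after rescaling, the measure of the bad radii tends to zero in every compact subset of $(0,\infty)$.

By Lemma~\ref{unbounded}, there are $p_1,p_2\in Z$ with $0<|p_1|<|p_2|$. Fix compact intervals $I_1\subset(0,|p_1|)$ and $I_2\subset(|p_1|,|p_2|)$. For each $j$ choose smooth, uniformly Lipschitz functions $\zeta_k(|x|)$ which increase from $0$ to $1$, and whose derivatives are supported on good radii in $I_k$. The forms
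\[
\omega_{ik}=1_{L_i}\,d\zeta_k,\qquad1\leq i\leq\Theta-1,\quad k=1,2,
\]
are smooth, closed and compactly supported. There are $2(\Theta-1)\geq4$ of them. By Lemma~\ref{forms}, for each $j$ there is a relation
\[
\sum c_{ik}\omega_{ik}=dh,\qquad\max|c_{ik}|=1.
\]

Set $c_{\Theta k}=0$, and recall that every $P_i$ contains $0$, $p_1$ and $p_2$. By Corollary~\ref{sheet}, on the $i$-th sheet $h-\sum_kc_{ik}\zeta_k$ is asymptotically constant in measure.

On the other hand, $h$ is locally constant in fixed small balls about $0$, $p_1$ and $p_2$. By Lemma~\ref{cores}, it takes a single value on all but $o(1)$ of the volume of each ball. Calling these values $h_0$, $h_1$ and $h_2$, we conclude that
\[
h_k-h_{k-1}=c_{ik}+o(1)\qquad\text{for all }1\leq i\leq\Theta.
\]
Comparing with $i=\Theta$ shows that every $c_{ik}$ tends to zero. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{estimate}]
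By the intrinsic monotonicity recalled in Appendix~\ref{app growth}, we have $\vol B(x,r)\leq8vr^3$ for $x\in B(p,R/2)$ and $r\leq R/2$. If the estimate failed, point-picking would give a complete nonflat stable immersion with cubic volume growth, contrary to Theorem~\ref{main}.
\end{proof}

\appendix

\section{Multivalued limits}\label{app limits}

We use three standard facts about Almgren's $\theta$-valued maps. Lipschitz maps extend from subsets with a comparable Lipschitz constant, and they are differentiable almost everywhere~\cite{DS1}. The graph of a Lipschitz map on $\R^3$ is an integral current without boundary~\cite{DS2}.

We also use Allard's strong constancy lemma~\cite{Allard}, in the following form. Let $u_j$ be nonnegative measures on $\R^3$, with bounded mass and common compact support. Suppose $\nabla u_j=b_j+\Div X_j$, where the measures $b_j$ have bounded mass and the masses of the $X_j$ tend to zero. Then the $u_j$ are precompact in total variation, and their limits lie in $L^1$.

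\begin{lemma}\label{multivalued}
Let $\Sigma_j\to\R^4$ be proper minimal immersions with locally bounded volume. Let $B$ be a ball and $P$ a hyperplane meeting it. Suppose $\chi_j:\Sigma_j\cap B\to[0,1]$ are bounded in $H^1$, that $\vol\{0<\chi_j<1\}\to0$, and that $\chi_j\Sigma_j\to\theta P$ as varifolds in $B$. Then $\theta$ is an integer.

If $F_j:\Sigma_j\cap B\to\R^m$ are bounded in $L^\infty\cap W^{1,p}$, where $1<p\leq2$, there is a $\theta$-valued map $F\in W^{1,p}_{\rm loc}(P\cap B)$ such that
\[
\int\chi_j\Phi(x,F_j)\to\int_P\sum_k\Phi(x,F^k),\qquad
\int\chi_j\Phi(x,F_j)\nabla F_j\to\int_P\sum_k\Phi(x,F^k)\nabla F^k
\]
for all $\Phi\in C_c(B\times\R^m)$. If $p=m=2$ and the $F_j$ have common compact support in $B$, then
\[
\int_P\sum_k\det(\partial_aF^k,\partial_bF^k)=0.
\]
\end{lemma}
\begin{proof}
Let $\pi$ be the projection onto $P$, and take $\Phi\geq0$ of class $C^1_c$. Apply the first variation formula to $\chi_j\Phi(x,F_j)\,\xi(\pi x)$, where $\xi$ is a vector field on $P$. Since the tilt tends to zero with respect to $\chi_j\vol$, the measures
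\[
u_j=\pi_\#\big(\chi_j\Phi(x,F_j)\vol\big)
\]
satisfy the hypotheses of Allard's lemma. By the area formula, $u_j$ differs by $o(1)$ in total variation from the sum of $\Phi(x,F_j)$ over the points of the fibre at which $\chi_j=1$.

Using countably many $\Phi$, we see that the counting measures of the values of $F_j$ on these fibres converge in measure. So $\theta$ is an integer, and we obtain a $\theta$-valued map $F$ satisfying the first formula.

By the $L^p$ bound, the second limit exists with some $\Psi^k\in L^p$ in place of $\nabla F^k$, where $\Psi^k$ depends only on $x$ and $F^k(x)$. Since $\nabla\chi_j\to0$ in $L^1$, the first variation formula gives
\begin{equation}\label{chain}
\nabla\sum_k\Phi(F^k)=\sum_kD\Phi(F^k)\Psi^k
\end{equation}
for $\Phi\in C^1(\R^m)$. Let $M$ be the maximal function of $\sum_k|\Psi^k|$. Taking the supremum over $1$-Lipschitz $\Phi$, we find that locally the distance from $F(x)$ to $F(y)$ is at most $C|x-y|(M(x)+M(y))$, for $x,y$ outside a null set. Hence $F\in W^{1,p}_{\rm loc}$. Comparing \eqref{chain} with the chain rule shows that $\Psi^k=\nabla F^k$.

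For the last statement, note that $F$ is $C\lambda$-Lipschitz on $\{M\leq\lambda\}$. The complement of this set is bounded and has measure $o(\lambda^{-2})$. Extend $F$ from this set to a $C\lambda$-Lipschitz map. For the extension the integral vanishes, because its graph has no boundary. The two integrals differ by $o(1)$ as $\lambda\to\infty$.
\end{proof}

\section{Intrinsic and extrinsic volume growth}\label{app growth}

For complete minimal immersions, intrinsic and extrinsic Euclidean volume growth are equivalent. We recall this fact from work of Florit-Simon, and include a proof of the direction we need.

Suppose $p$ maps to the origin. Let $d$ be the intrinsic distance from $p$, and set $v(r)=\vol B(p,r)$. Since $\Delta|x|^2=6$, for almost every $r$ we have
\[
3v(r)=\int_{\partial B(p,r)}\langle x,\nabla d\rangle\leq\int_{\partial B(p,r)}|x|\leq rv'(r).
\]
So $v(r)/r^3$ is nondecreasing, and is at least $\frac43\pi$. If it is bounded then it converges, and integrating gives
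\[
0\leq\int_{B(p,R)}(d-|x|)\leq Rv(R)-4\int_0^Rv(r)\,dr=o(R^4).
\]
The integrand is nonnegative and $2$-Lipschitz, and every intrinsic ball has at least Euclidean volume. Hence $d-|x|=o(d)$. The immersion is therefore proper, with finite density at infinity.

\begin{thebibliography}{99}

\bibitem{Allard} W.~K.~Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986), 1--28.

\bibitem{Almgren} F.~J.~Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. (2) \textbf{84} (1966), 277--292.

\bibitem{ACS} L.~Ambrozio, A.~Carlotto and B.~Sharp, \emph{Comparing the Morse index and the first Betti number of minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018), 379--410.

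\bibitem{Bar} C.~B\"ar, \emph{Extrinsic bounds for eigenvalues of the Dirac operator}, Ann. Global Anal. Geom. \textbf{16} (1998), 573--596.

\bibitem{Bellettini} C.~Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. \textbf{240} (2025), 1--34.

\bibitem{Carron} G.~Carron, \emph{$L^2$-cohomologie et in\'egalit\'es de Sobolev}, Math. Ann. \textbf{314} (1999), 613--639.

\bibitem{Chernoff} P.~R.~Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973), 401--414.

\bibitem{ChodoshGianocca} O.~Chodosh and M.~Gianocca, \emph{Minimal hypersurfaces of Morse index one}, arXiv:2607.27444.

\bibitem{ChodoshLi} O.~Chodosh and C.~Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. \textbf{233} (2024), 1--31.

\bibitem{CLMS} O.~Chodosh, C.~Li, P.~Minter and D.~Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, Ann. of Math. (2) \textbf{204} (2026), 423--453.

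\bibitem{DS1} C.~De Lellis and E.~Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. \textbf{211} (2011), no.~991.

\bibitem{DS2} C.~De Lellis and E.~Spadaro, \emph{Multiple valued functions and integral currents}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{14} (2015), 1239--1269.

\bibitem{doCarmoDajczer} M.~do Carmo and M.~Dajczer, \emph{Rotation hypersurfaces in spaces of constant curvature}, Trans. Amer. Math. Soc. \textbf{277} (1983), 685--709.

\bibitem{doCarmoPeng} M.~do Carmo and C.~K.~Peng, \emph{Stable complete minimal surfaces in $\R^3$ are planes}, Bull. Amer. Math. Soc. \textbf{1} (1979), 903--906.

\bibitem{FCS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{HLW} H.~Hong, H.~Li and G.~Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

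\bibitem{Li} C.~Li, \emph{Index and topology of minimal hypersurfaces in $\R^n$}, Calc. Var. Partial Differential Equations \textbf{56} (2017), Paper No.~180.

\bibitem{Lynch} S.~Lynch, \emph{The Cheng--Yau gradient estimate for Jacobi fields}, arXiv:2611.12758.

\bibitem{Mackey} G.~W.~Mackey, \emph{A theorem of Stone and von Neumann}, Duke Math. J. \textbf{16} (1949), 313--326.

\bibitem{Mazet} L.~Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem{Micallef} M.~J.~Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. \textbf{19} (1984), 57--84.

\bibitem{MichaelSimon} J.~H.~Michael and L.~Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{Pogorelov} A.~V.~Pogorelov, \emph{On the stability of minimal surfaces}, Soviet Math. Dokl. \textbf{24} (1981), 274--276.

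\bibitem{Ros} A.~Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006), 69--92.

\bibitem{Ross} M.~Ross, \emph{Complete nonorientable minimal surfaces in $\R^3$}, Comment. Math. Helv. \textbf{67} (1992), 64--76.

\bibitem{Schoen} R.~Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. \textbf{103} (1983), 111--126.

\bibitem{SchoenSimon} R.~Schoen and L.~Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem{SSY} R.~Schoen, L.~Simon and S.-T.~Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975), 275--288.

\end{thebibliography}
\end{document}
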